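\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{construction}[thm]{Construction}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bG}{\mathbb G}
\newcommand{\bH}{\mathbb H}
\newcommand{\bM}{\mathbb M}
\newcommand{\Qp}{\bQ_p}
\newcommand{\Qpbar}{\overline{\bQ}_p}
\newcommand{\barK}{\overline K}
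\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\mH}{\mathrm H}
\newcommand{\mR}{\mathrm R}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\pst}{\mathrm{pst}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\ka}{\mathfrak a}
\newcommand{\kb}{\mathfrak b}
\newcommand{\kg}{\mathfrak g}
\newcommand{\kh}{\mathfrak h}
\newcommand{\ksl}{\mathfrak{sl}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Crystalline representations that force bad reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We work over $p$-adic fields with residue field $\overline{\bF}_p$. For every $p$, we construct a smooth projective fourfold and an irreducible crystalline subrepresentation of its cohomology that occurs in no variety with good reduction, even after a finite extension and a Tate twist. Thus the converse of the crystalline comparison theorem fails even when one is free to change the variety. This follows from a rigidity theorem for arbitrary smooth proper families: if a very general fiber shares a Galois subquotient with any other variety, then either the monodromy acts on that subquotient as it would on a $p$-divisible group, or the two varieties share a Hodge structure and a system of $\ell$-adic representations. We also deduce that a very general hypersurface of general type and dimension at least two is determined by its $p$-adic Galois representation.
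\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main result on good reduction}

Fix a prime $p$ and put $K_0=W(\overline{\bF}_p)[\frac1p]$. In this article $K$ is a finite extension of $K_0$, so that $\Gal_K$ is the inertia group of a finite extension of $\Qp$. For a variety $Y$ over $\barK$ we write $\mH^i_\ell(Y)=\mH^i_{\text{\'et}}(Y,\bQ_\ell)$. An open subgroup of $\Gal_K$ acts on this space.

Varieties with good reduction have crystalline cohomology. In the other direction, an abelian variety has good reduction once its $\mH^1_p$ is crystalline, and Andreatta--Iovita--Kim \cite{AIK} proved a criterion for curves in terms of the unipotent fundamental group. Such converses are what allow Diao--Yao \cite{DY} and Duan \cite{Duan} to turn rigidity of crystallinity into rigidity of good reduction, for abelian varieties and for curves. One would like to know what remains of them for arbitrary varieties.

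A variety with crystalline cohomology can of course have bad reduction; take a curve whose stable reduction is singular and of compact type. But in that example the representation is still accounted for by another variety with good reduction, the Jacobian. So let us allow as much freedom as possible. We say that a $p$-adic representation $V$ \emph{occurs in} $\mH^i_p(Y)$ if, on some open subgroup of $\Gal_K$, it is isomorphic to a subquotient of $\mH^i_p(Y)(j)$ for some $j\in\bZ$. If a crystalline representation occurs in the cohomology of a smooth projective variety, does it occur in the cohomology of one with good reduction? Our first theorem says that it need not.

\begin{thm}\label{thm: main}
For every prime $p$, there exist a finite extension $K/K_0$, a smooth projective fourfold $X$ over $K$, and an irreducible crystalline subrepresentation $V\subset \mH^4_p(X_{\barK})$ with Hodge--Tate weights in $\{0,1,2\}$, having the following property. If $Y$ is a smooth proper variety over $\barK$ and $V$ occurs in $\mH^i_p(Y)$, then the Galois action on $\mH^i_\ell(Y)$ has infinite image for every $\ell\neq p$. In particular, $V$ occurs in the cohomology of no variety with good reduction.
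\end{thm}

For $X$ one can take a smooth compactification of
\[
 (1-w_1^m)(1-w_2^m)\cdots(1-w_5^m)=s,\qquad m=p^6-1,
\]
where $s\in K_0$ is very general with $|s|>1$. Here and below, a property holds for a \emph{very general} point of a smooth $K$-variety $S$ if it holds outside a countable union of nowhere dense subsets of $S(K)$. Such points are dense by Baire's theorem.

\begin{rmk}
The range of weights is optimal: every crystalline representation of $\Gal_K$ with weights in $\{0,1\}$ occurs in an abelian variety with good reduction (Proposition~\ref{prop: weights 0 1}).
\end{rmk}

\subsection{Rigidity of common subquotients}

Theorem~\ref{thm: main} holds because the small piece $V$ determines a much larger part of the cohomology of $X$, including a part on which the bad reduction is visible. This is a general phenomenon.

Fix a field isomorphism $\bC_p\cong\bC$, and let $\mH^i_B$ denote the resulting rational Betti cohomology. Let $f\colon X\to S$ be a smooth proper morphism, where $S$ is a smooth geometrically connected variety over $K$, and fix $n\geq0$. For $s\in S(K)$, let $X_s$ be the geometric fiber, and let
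\[
 \kg_s\subset\End \mH^n_B(X_s)
\]
be the Lie algebra of the Zariski closure of the monodromy group. It is semisimple. Each of its ideals $\kb$ is a Hodge substructure, and $\kb\otimes\bQ_\ell$ is stable under an open subgroup of $\Gal_K$. Suppose that $V_1\subset V_2\subset \mH^n_p(X_s)$ are stable under an open subgroup, and put $V=V_2/V_1$. We define
\[
 \kb_V=\text{the image in $\End(V)$ of }\{\xi\in\kb\otimes\Qp:\ \xi V_1\subset V_1,\ \xi V_2\subset V_2\}.
\]
This is again a de Rham representation of an open subgroup.

\begin{thm}\label{thm: rigidity}
The following holds for very general $s\in S(K)$. For every smooth proper variety $Y$ over $\barK$ and every $i\geq 0$, there is a decomposition into ideals $\kg_s=\ka\oplus\kb$ such that:
\begin{enumerate}
\item There is an injective Lie algebra homomorphism $\ka\to\End \mH^i_B(Y)$ which is a morphism of Hodge structures. For every prime $\ell$, its tensor product with $\bQ_\ell$ commutes with an open subgroup of $\Gal_K$.
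\item If a subquotient $V=V_2/V_1$ of $\mH^n_p(X_s)$ as above occurs in $\mH^i_p(Y)$, then all Hodge--Tate weights of $\kb_V$ are $\geq-1$.
\end{enumerate}
\end{thm}

The exceptional set of $s$ does not depend on $Y$, and nothing is assumed about the reduction of $X_s$ or $Y$. Suppose for instance that $\kg_s$ is simple. If a single subquotient $V$ for which $(\kg_s)_V$ has a weight $\leq-2$ occurs in $\mH^i_p(Y)$, then $\kb=0$. All of $\kg_s$ then appears in $\End\mH^i(Y)$, in the Hodge realization and in every $\ell$-adic realization.

Theorem~\ref{thm: rigidity} may be regarded as a substitute for the Tate conjecture, which is false over $p$-adic fields. The standard counterexamples come from Serre--Tate theory, which produces many non-isogenous abelian varieties with isogenous $p$-divisible groups. In those examples the weights of $\End(V)$ are $\geq-1$. The theorem shows that, at very general points, this bound is the only way to avoid conclusion (1). Here is a second application.

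\begin{thm}\label{thm: Torelli}
Let $n\geq2$ and $d\geq n+3$, and let $X$ be a very general hypersurface of degree $d$ in $\mathbb P^{n+1}_K$. Let $Y$ be a smooth proper variety over $\barK$ such that $\mH^n_p(Y)\cong\mH^n_p(X_{\barK})$ on an open subgroup of $\Gal_K$. Then $\mH^n_B(Y)\cong \mH^n_B(X_{\barK})$ as rational Hodge structures. If $Y$ is also a hypersurface of degree $d$ in $\mathbb P^{n+1}$, then $Y\cong X_{\barK}$.
\end{thm}

\begin{rmk}
We point out two limitations. First, the proofs need the residue field to be infinite. Theorem~\ref{thm: Torelli} is in fact false over some finite extensions of $\Qp$ (Example~\ref{example: finite}), and we do not know whether Theorem~\ref{thm: main} holds over such fields. Second, the representation $V$ of Theorem~\ref{thm: main} is cut out by Frobenius slopes, not by a correspondence. So we do not decide whether a \emph{motive} with crystalline realization always comes from a variety with good reduction.
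\end{rmk}

\subsection{The theorems of Shimizu and Bakker--Tsimerman}

The proof of Theorem~\ref{thm: rigidity} has two main inputs. The first says that, near any point, only the Hodge filtration of Fontaine's module moves.

\begin{thm}[Scholze, Shimizu]\label{thm: Shimizu}
Let $f\colon X\to S$ be smooth and proper with $S$ smooth over $K$, and let $n\geq 0$. For every sufficiently small closed polydisc $U$ around a point of $S(\barK)$, there are an isocrystal $D$ over $K_0$ and a horizontal isomorphism
\[
 D\otimes_{K_0}\cO_U\cong\cH^n_{\dR}(X/S)|_U,
\]
defined over a finite extension of $K$, with the following property. For every $s\in U(\barK)$, the de Rham comparison isomorphism carries $D_{\pst}(\mH^n_p(X_s))$ onto $D$, compatibly with Frobenius.
\end{thm}

Indeed, $\mR^nf_*\Qp$ is de Rham and corresponds to the Gauss--Manin connection \cite[Theorem 8.8]{Scholze}. The connection is trivial near the given point, so the local system is horizontal de Rham there. By \cite[Theorem 1.9]{Shimizu} it becomes horizontal semistable over a finite extension. We take for $D$ the associated $(\varphi,N)$-module, whose formation commutes with passing to a point.

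For the second input, let $T$ be a smooth connected complex variety, let $z\in T$, and let $\bH$ be a finite direct sum of polarizable integral variations of Hodge structure on $T$. Let $G$ be the identity component of the Zariski closure of the monodromy group at $z$, and let $\check D=G(\bC)\cdot F_z$ be the orbit of the Hodge filtration. This is a smooth projective variety. Parallel transport on a small ball $T^\circ$ around $z$ defines the period map $\Pi\colon T^\circ\to\check D$.

\begin{thm}[Bakker--Tsimerman, {\cite[Theorem 1.1]{BT}}]\label{thm: BT}
Let $Z\subset\check D$ be an irreducible closed algebraic subvariety, and let $\Gamma$ be an irreducible component of $\Pi^{-1}(Z)$. If $\Gamma$ is Zariski dense in $T$, then $\codim_{T^\circ}\Gamma\geq\codim_{\check D}Z$.\footnote{This is the case $T\times Z$ of their theorem, which is stated for a variation of a single weight. Tensoring the summands of $\bH$ with constant Hodge structures makes the weights equal and changes neither $G$ nor $\check D$.}
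\end{thm}

\subsection{Outline of the proofs}

An isomorphism between subquotients of $\mH^n_p(X_s)$ and $\mH^i_p(Y)$ gives a relation between two Hodge filtrations. By the Dieudonn\'e--Manin theorem, this relation has coefficients in $\Qpbar$. The field $\Qpbar$ is a countable union of compact sets, while $K$ is not locally compact. In \S\ref{sec: spreading} we deduce that, for very general $s$, the variety $Y$ can be deformed along with $X_s$ so that the relation persists on a formal neighborhood of $s$.

In \S\ref{sec: rigidity} we move this formal solution to $\bC$ and take its Zariski closure $T$. The ideal $\kb$ is the part of the monodromy over $T$ that does not act on the cohomology of $Y$. By Theorem~\ref{thm: BT}, the solution set has the expected dimension. Therefore it survives when the relation is perturbed by $\exp(\varepsilon\xi)$ with $\xi\in\kb\otimes\bC$. We obtain two curves of filtrations that satisfy Griffiths transversality and differ by $\exp(\varepsilon\xi)$ with $\varepsilon$ nonconstant. This forces $\xi$ to lower the filtration by at most one step.

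In \S\ref{sec: hypergeometric} we exhibit a rank five local system with monodromy $\ksl_5$ and Hodge--Tate weights $0,1,2,3,4$, whose fibers near $\infty$ have bad reduction and Frobenius slopes $1,1,1,3,4$. The slope one part gives the representation $V$. The applications are completed in \S\ref{sec: proofs}.

Several of these ideas have precedents. Applying Theorem~\ref{thm: BT} to $p$-adic period maps through their power series is due to Lawrence--Venkatesh \cite{LV}. They use it to bound the set of fibers, within one family with good reduction, that have a given Galois representation. Here $Y$ ranges over all varieties and only a subquotient is given. Baldi--Klingler--Ullmo \cite{BKU} combined Theorem~\ref{thm: BT} with Griffiths transversality in their study of Hodge loci. The first step of Lemma~\ref{lem: analytic} is a standard device in the model theory of analytic functions (see for instance \cite{Kirby}). It is also a familiar observation that Griffiths transversality should keep most crystalline representations from being geometric. That observation does not apply to our $V$, which is geometric. A different kind of transcendence theory for $p$-adic periods is developed by Howe--Klevdal \cite{HK}.

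\subsection*{Notation and conventions}
\begin{itemize}
\item Put $C=\widehat{\barK}=\bC_p$. Varieties need not be connected. A set is \emph{meagre} if it is a countable union of nowhere dense sets.
\item For a de Rham representation $V$ of an open subgroup of $\Gal_K$, the module $D_{\pst}(V)$ is an isocrystal over $K_0$. We put $D_C(V)=D_{\pst}(V)\otimes_{K_0}C$, with its Hodge filtration $F^\bullet$. This is an exact tensor functor, and it sends morphisms to strict morphisms. The \emph{Hodge--Tate weights} of $V$ are the jumps of $F^\bullet$, so that $\Qp(-1)$ has weight $1$. We write $t_N$ and $t_H$ for the sum of the slopes and the sum of the weights.
\item For $Y$ smooth and proper over $\barK$, the comparison theorems and the isomorphism $C\cong\bC$ give identifications
\[
 \mH^i_\ell(Y)=\mH^i_B(Y)\otimes\bQ_\ell,\qquad D_C(\mH^i_p(Y))=\mH^i_{\dR}(Y)\otimes_{\barK}C=\mH^i_B(Y)\otimes\bC.
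\]
\end{itemize}

\section{Spreading out from a very general point}\label{sec: spreading}

In this section we show that relations between Hodge filtrations which hold at a very general point continue to hold on its formal neighborhood.

\subsection{An analytic lemma}

Let $\Delta=\Delta^d\times\Delta^e$ be a closed unit polydisc over a finite extension of $K$, with coordinates $(x,y)$.

\begin{lem}\label{lem: analytic}
Let $\mathcal A$ be a countable set of analytic functions on $\Delta$. There is a meagre set $\Sigma\subset\cO_K^d$ with the following property. Let $z=(x_0,y_0)\in\Delta(\barK)$ with $x_0\in\cO_K^d\setminus\Sigma$. Then there is a germ of an analytic map $\rho\colon(\Delta^d,x_0)\to(\Delta^e,y_0)$, defined over a finite extension of $K$, such that every element of $\Qpbar[\mathcal A]$ vanishing at $z$ vanishes on the graph of $\rho$.
\end{lem}

\begin{proof}
Enlarge $\mathcal A$ so that it is stable under partial derivatives, and put $R=\Qpbar[\mathcal A]$. Given $z\in\Delta(\barK)$, let $I\subset R$ be the ideal of functions vanishing at $z$. Choose $h_1,\dots,h_r\in I$ with $r$ maximal such that $\eta=dh_1\wedge\dots\wedge dh_r$ is nonzero at $z$. Let $M$ be the smooth germ $\{h_1=\dots=h_r=0\}$ at $z$.

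We first check that $I$ vanishes on $M$. Some of the coordinates of $\Delta$, say $w$, form a coordinate system on $M$. The Jacobian $\delta$ of $(h_1,\dots,h_r)$ with respect to the remaining ones is nonzero at $z$. For $h\in I$, the coefficients of $dh\wedge\eta$ lie in $R$ and vanish at $z$ by maximality of $r$, so they lie in $I$. Up to sign, $\delta\cdot\partial(h|_M)/\partial w_k$ is the restriction of one of these coefficients. Hence $I$ generates a proper ideal of $\cO_{M,z}$ that is stable under all partial derivatives. Such an ideal is zero.

If the projection $M\to\Delta^d$ is a submersion at $z$, a local section gives $\rho$. Let $\Sigma$ be the set of $x_0\in\cO_K^d$ for which the projection fails to be a submersion for some $y_0$. We must show that $\Sigma$ is meagre.

Consider such a point $z=(x_0,y_0)$. Choose a maximal subset $x'$ of the coordinates $x$ whose differentials are independent on $M$ at $z$. It has fewer than $d$ elements. Complete it by a subset $y'$ of the coordinates $y$ to a coordinate system $w=(x',y')$ on $M$, and write $dx'$ for the wedge product of the differentials of $x'$. For every $k$, the coefficients of $dx_k\wedge dx'\wedge\eta$ lie in $I$, hence vanish on $M$. So $x|_M$ depends on $x'$ alone. Since $\Qpbar$ is dense in $C$, we can move $y'$ slightly and find $z_1\in\Delta(C)$ with
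\begin{equation}\label{eq: system}
 x(z_1)=x_0,\qquad y'(z_1)\text{ has entries in }\Qpbar,\qquad h_1(z_1)=\dots=h_r(z_1)=0,\qquad\delta(z_1)\neq0.
\end{equation}

Write $h_k=\sum_jc_{kj}m_j$, where the $m_j$ are monomials in elements of $\mathcal A$ and $c_{kj}\in\Qpbar$. There are countably many possibilities for $r$, for the list of monomials, and for the subsets $x',y'$; fix one. Now let $c=(c_{kj})$ vary over $C$, and let $\mathcal N$ be the set of pairs $(z_1,c)$ satisfying the last two conditions of \eqref{eq: system}. It is a separable metric space. By the implicit function theorem, $(z_1,c)\mapsto(x'(z_1),y'(z_1),c)$ is a local homeomorphism. Therefore $\mathcal N$ is covered by the images of countably many continuous sections $\phi$, each defined on a product of closed balls $B'\times B''$, where $x'\in B'$ and $(y',c)\in B''$.

The $\Qpbar$-points of $B''$ form a countable union of compact sets $\Omega$, because $\Qp$ has countably many finite extensions. By \eqref{eq: system}, $\Sigma$ is covered by countably many sets of the form
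\[
 \{x(\phi(x',\omega)):\ x'\in B',\ \omega\in\Omega\}\subset C^d.
\]
Such a set is closed, since $\Omega$ is compact and $x'$ is part of $x$. Its fibers under $x\mapsto x'$ are compact. As $x'$ omits at least one coordinate and no ball in $K$ is relatively compact, the set contains no ball of $\cO_K^d$. So it meets $\cO_K^d$ in a nowhere dense set.
\end{proof}

\subsection{Relations between period maps}

For an isocrystal $D$ over $K_0$, let $D^\circ$ be the $\Qp^{\mathrm{ur}}$-span of the vectors $v$ such that $\varphi^av=p^bv$ for some $a\geq1$ and $b\in\bZ$. The Dieudonn\'e--Manin theorem gives $D=D^\circ\otimes_{\Qp^{\mathrm{ur}}}K_0$. This rational structure is functorial and is unchanged by Tate twists. In particular, all sub-isocrystals, and all isomorphisms between subquotients of isocrystals, are defined over $\Qp^{\mathrm{ur}}$.

Let $f\colon X\to S$ and $n$ be as in Theorem~\ref{thm: rigidity}. For $s\in S(\barK)$, let $\Fl_s$ be the variety of filtrations of $D_C(\mH^n_p(X_s))$ of the same type as the Hodge filtration. By the above, it has a canonical model over $\Qpbar$. The Gauss--Manin connection is trivial on the formal completion $\widehat S_s$ of $S_C$ at $s$, which gives a formal period map $\widehat\Pi\colon\widehat S_s\to\Fl_s$. Under $C\cong\bC$, it becomes the Taylor expansion of the complex period map. We use primes for the same objects attached to a second family.

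\begin{prop}\label{prop: spreading}
The following holds for very general $s\in S(K)$. For every smooth proper $Y$ over $\barK$ and every $i$, there exist a smooth proper family $f'\colon\mathcal Y\to S'$ over a smooth $\barK$-variety, a point $t\in S'(\barK)$ with $\mathcal Y_t\cong Y$, and a morphism $\rho\colon\widehat S_s\to\widehat S'_t$ defined over $\barK$, such that
\[
 (\widehat\Pi,\widehat\Pi'\circ\rho)\colon\widehat S_s\to\Fl_s\times\Fl'_t
\]
factors through every locally closed subvariety that is defined over $\Qpbar$ and contains the pair of Hodge filtrations at $(s,t)$. Here $\widehat\Pi'$ is the period map of $f'$ in degree $i$.
\end{prop}

\begin{proof}
Every $Y$ is a fiber of a smooth proper family over a smooth $\bQ$-variety $S'$, and there are countably many such families. The spaces $S(K)$ and $S'(\barK)$ are second countable. So they are covered by countably many polydiscs $U$ and $U'$ as in Theorem~\ref{thm: Shimizu}, where $U$ has center and coordinates defined over $K$. It suffices to treat one family $f'$, one degree $i$, and one pair $(U,U')$.

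We may assume that $\cH^n_{\dR}|_U$ has a basis adapted to the Hodge filtration. Expressing it in terms of a basis of $D^\circ$ gives an invertible matrix $P$ of analytic functions on $U$. For each $s\in U(K)$, the map $\widehat\Pi$ is obtained by applying the Taylor expansion of $P$ at $s$ to the standard flag. Define $P'$ on $U'$ in the same way. That $(P,P')$ carries the standard pair of flags into a given closed subvariety defined over $\Qpbar$ is expressed by polynomial equations over $\Qpbar$ in the entries of $P$ and $P'$. Now apply Lemma~\ref{lem: analytic} to $U\times U'$ and the set of these entries.
\end{proof}

\section{Proof of the rigidity theorem}\label{sec: rigidity}

\subsection{A consequence of the Ax--Schanuel theorem}

This subsection takes place over $\bC$. Let $\bH$ and $\bH'$ be polarizable integral variations of Hodge structure on a smooth connected variety $T$, with complex fibers $H$ and $H'$ at $z\in T$. Let $G$, $\check D$ and $\Pi$ be attached to $\bH\oplus\bH'$. Suppose we are given subspaces and a linear isomorphism
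\[
 D_1\subset D_2\subset H,\qquad D_1'\subset D_2'\subset H',\qquad \beta\colon D_2/D_1\xrightarrow{\sim}D_2'/D_1'.
\]
Let $\Omega$ be the variety of pairs of filtrations $(F,F')$ of the same type as at $z$, for which all the spaces $F^a\cap D_k$ and $F'^a\cap D_k'$ have the same dimensions as at $z$. A point $w=(F,F')\in\Omega$ induces two filtrations on $D_2/D_1$: a filtration $\psi(w)$ coming from $F$, and a filtration $\psi'(w)$ coming from $F'$ via $\beta$. Put
\begin{equation}\label{eq: W}
 W=\{w\in\Omega:\ \psi(w)=\psi'(w)\}.
\end{equation}
This is a locally closed subvariety of a product of two flag varieties.

\begin{prop}\label{prop: horizontal}
Suppose that $\gamma\colon\Spec\bC[\![\tau]\!]\to T$ is an arc centered at $z$ with Zariski dense image, and that $\Pi\circ\gamma$ factors through $W$. Let $\xi\in\Lie G_\bC$ act as zero on $H'$ and preserve $D_1$ and $D_2$. Then the induced endomorphism $\bar\xi$ of $D_2/D_1$ satisfies $\bar\xi F_z^a\subset F_z^{a-1}$ for all $a$.
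\end{prop}

\begin{proof}
Let $Z\subset\check D$ be the Zariski closure of the arc $\Pi\circ\gamma$, and let $c$ be its codimension. Then $Z$ is irreducible, and $Z\cap W$ is an open neighborhood of $\Pi(z)$ in $Z$. The analytic germs vanishing on $\gamma$ form a prime ideal, so $\gamma$ lies on some irreducible component $\Gamma$ of $\Pi^{-1}(Z)$. This component is Zariski dense in $T$. Theorem~\ref{thm: BT} gives $\dim\Gamma\leq\dim T-c$.

Now perturb $Z$, and consider
\[
 \widetilde\Gamma=\{(b,\varepsilon)\in T^\circ\times\bC:\ \exp(-\varepsilon\xi)\Pi(b)\in Z\}.
\]
Since $\check D$ is smooth, every component of $\widetilde\Gamma$ has dimension at least $\dim T+1-c$. Let $b_0\in\Gamma$ be a point close to $z$ that lies on no other component of $\Pi^{-1}(Z)$. Near $(b_0,0)$, the slice $\widetilde\Gamma\cap\{\varepsilon=0\}$ equals $\Gamma$, which has smaller dimension. Hence there is a holomorphic arc $u\mapsto(b(u),\varepsilon(u))$ in $\widetilde\Gamma$, starting at $(b_0,0)$, on which $\varepsilon$ is not constant.

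For small $u$, the point $w(u)=\exp(-\varepsilon(u)\xi)\Pi(b(u))$ lies in $W$. The element $\exp(\varepsilon\xi)$ preserves $D_1,D_2$ and is the identity on $H'$. So $\Pi(b(u))\in\Omega$, and the filtrations $\Psi(u)=\psi(\Pi(b(u)))$ and $\Psi'(u)=\psi'(\Pi(b(u)))$ of $D_2/D_1$ are related by
\begin{equation}\label{eq: two curves}
 \Psi(u)=\exp(\varepsilon(u)\bar\xi)\,\Psi'(u).
\end{equation}
Both of them satisfy Griffiths transversality. Indeed, along the arc, $F^a\cap D_2$ is a vector bundle surjecting onto $\Psi^a$. The derivative of any of its sections lies in $F^{a-1}\cap D_2$, because $D_2$ is constant. The same applies to $\Psi'$.

Let $v(u)$ be a section of $\Psi'^a$. By \eqref{eq: two curves} and transversality for $\Psi$,
\[
 \frac{d}{du}\big(\exp(\varepsilon\bar\xi)v\big)=\exp(\varepsilon\bar\xi)\big(\dot\varepsilon\,\bar\xi v+\dot v\big)\ \in\ \Psi^{a-1}=\exp(\varepsilon\bar\xi)\Psi'^{\,a-1}.
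\]
Transversality for $\Psi'$ gives $\dot v\in\Psi'^{\,a-1}$, and so $\dot\varepsilon\,\bar\xi v\in\Psi'^{\,a-1}$. As $\dot\varepsilon$ is not identically zero, we get $\bar\xi\Psi'^a\subset\Psi'^{\,a-1}$ along the whole arc, and in particular at $u=0$. There $\Psi'=\Psi$ is the filtration induced by $F_{b_0}$. Letting $b_0$ tend to $z$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm: rigidity}}

Let $s$ be as in Proposition~\ref{prop: spreading}. Given $Y$ and $i$, let $f'\colon\mathcal Y\to S'$, $t$ and $\rho$ be as provided there.

\smallskip\noindent\emph{Step 1: the variety $T$.}
Choose an arc $\gamma_0\colon\Spec\barK[\![\tau]\!]\to S_{\barK}$ centered at $s$ with Zariski dense image. For example, send a system of local parameters to the algebraically independent series $\exp(\tau^k)-1$. Let $T$ be a resolution of singularities of the Zariski closure of $(\gamma_0,\rho\circ\gamma_0)$ in $S_{\barK}\times S'$. By properness, this arc lifts to an arc $\gamma$ in $T$, centered at a point $z\in T(\barK)$ over $(s,t)$. The arc $\gamma$ is Zariski dense, and remains so over $C\cong\bC$ because $\barK[\![\tau]\!]\otimes_{\barK}C\to C[\![\tau]\!]$ is injective.

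Let $\bH$ and $\bH'$ be the pullbacks to $T$ of $\mR^nf_*\bQ$ and $\mR^if'_*\bQ$. After replacing $T$ by a connected finite \'etale cover and lifting $\gamma$, we may assume that the monodromy group of $\bH\oplus\bH'$ has connected Zariski closure $G$. Put
\[
 \kh=\Lie G\subset\End\mH^n_B(X_s)\oplus\End\mH^i_B(Y).
\]
This Lie algebra is semisimple \cite[II, 4.2.9]{Deligne}. Since $T\to S_{\barK}$ is dominant, the image of $\pi_1(T(\bC))$ in $\pi_1(S(\bC))$ has finite index. So the first projection maps $\kh$ onto $\kg_s$.

\smallskip\noindent\emph{Step 2: the realizations of $\kh$.}
As $G$ is semisimple, $\kh$ is the annihilator of the $G$-invariants in finitely many spaces $\mH^n_B(X_s)^{\otimes a}\otimes\mH^i_B(Y)^{\otimes b}$. (Duals are not needed, because $G$ acts trivially on both determinants.) Let $\overline Z_{a,b}$ be a smooth compactification of the fiber product over $T$ of $a$ copies of $X_T$ and $b$ copies of $\mathcal Y_T$. By the theorem of the fixed part \cite[II, 4.1.1]{Deligne}, the invariants are the K\"unneth projection of the image of
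\[
 \mH^*_B(\overline Z_{a,b})\to\mH^*_B(X_s^a\times Y^b).
\]
All the comparison isomorphisms respect pullbacks and the K\"unneth formula. It follows that $\kh$ is a Hodge substructure, that $\kh\otimes\bQ_\ell$ is stable under an open subgroup of $\Gal_K$, and that
\begin{equation}\label{eq: comparison}
 D_C(\kh\otimes\Qp)=\kh\otimes\bC.
\end{equation}

\smallskip\noindent\emph{Step 3: proof of (1).}
Let $\kb$ and $\kb'$ be the ideals of $\kh$ that act as zero on $\mH^i_B(Y)$ and on $\mH^n_B(X_s)$, respectively. Write $\kh=\widetilde\ka\oplus\kb\oplus\kb'$ as a sum of ideals. Then $\kg_s=\ka\oplus\kb$, where $\ka$ is the first projection of $\widetilde\ka$, and $\widetilde\ka$ is the graph of an injective Lie algebra homomorphism $\ka\to\End\mH^i_B(Y)$. The Deligne torus and the Galois group act by Lie algebra automorphisms, and a semisimple Lie algebra has finitely many ideals. So $\widetilde\ka$ is preserved by the Deligne torus, which is connected, and $\widetilde\ka\otimes\bQ_\ell$ is preserved by an open subgroup of $\Gal_K$. This proves (1).

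\smallskip\noindent\emph{Step 4: proof of (2).}
Suppose that $V_2/V_1\cong V_2'/V_1'$ on an open subgroup, where $V_1'\subset V_2'\subset\mH^i_p(Y)(j)$. Replace $\bH'$ by $\bH'(j)$, which only shifts its filtration. Put $D_k=D_C(V_k)$ and $D'_k=D_C(V_k')$, and let $\beta$ be the induced filtered isomorphism. These data come from isocrystals. Hence the variety $W$ of \eqref{eq: W} is defined over $\Qpbar$, and it contains the pair of Hodge filtrations at $(s,t)$. By Proposition~\ref{prop: spreading}, $\Pi\circ\gamma$ factors through $W$.

By \eqref{eq: comparison} and the exactness of $D_C$, the space $D_C(\kb_V)$ consists of the endomorphisms $\bar\xi$, where $\xi\in\kh\otimes\bC$ acts as zero on $\mH^i_B(Y)\otimes\bC$ and preserves $D_1$ and $D_2$. Proposition~\ref{prop: horizontal} shows that $D_C(\kb_V)\subset F^{-1}\End(D_2/D_1)$. This is (2).\qed

\section{A hypergeometric family of fourfolds}\label{sec: hypergeometric}

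We now construct the representation of Theorem~\ref{thm: main}. Put
\[
 m=p^6-1,\qquad (a_1,a_2,a_3)=(1,p^2,p^4),\qquad a_4=a_5=1+p^2+p^4.
\]
Let $E=\Qp(\mu_m)\subset K_0$, which has degree $6$ over $\Qp$, and let $E_0=\bQ(\mu_m)\subset E$. For a finite field $\bF_q\supset\bF_{p^6}$ with Teichm\"uller character $\omega$, put
\[
 \chi_k=\omega^{a_k(q-1)/m}\colon\bF_q^\times\to E_0^\times.
\]
The characters $\chi_1,\dots,\chi_4$ are distinct and nontrivial, and $\chi_5=\chi_4$. We write $\cL_{\chi_k}$ for the Kummer sheaf with trace function $\chi_k$, and $J(\theta,\theta')=\sum_{u\neq0,1}\theta(u)\theta'(1-u)$ for Jacobi sums.

\begin{construction}\label{constr: family}
Over $\cO_E$, consider
\[
 \cU=\{w\in\mathbb A^5:\ w_k\neq0\text{ and }w_k^m\neq1\text{ for all }k\},\qquad \pi\colon\cU\to\bG_m,\quad w\mapsto\prod_{k=1}^5(1-w_k^m).
\]
The group $A=\mu_m^5$ acts freely on $\cU$ and preserves $\pi$. The quotient is $(\bG_m\setminus\{1\})^5$, with coordinates $u_k=1-w_k^m$. Let $\chi\colon A\to E_0^\times$ be the character whose eigensheaf on this quotient is $\bigotimes_k\cL_{\chi_k}(1-u_k)$. For a place $\lambda$ of $E_0$ not dividing $p$, put $\cH_\lambda=(\mR^4\pi_!E_{0,\lambda})^\chi$.

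By equivariant resolution of the generic fiber, there are a dense open $S\subset(\bG_m\setminus\{1\})_E$ and a smooth projective family $f\colon X\to S$ with an action of $A$, containing $\cU_S$ as the complement of a relative normal crossings divisor.
\end{construction}

\subsection{The $\ell$-adic realization}

\begin{lem}\label{lem: l-adic}
\begin{enumerate}
\item On $(\bG_m\setminus\{1\})_{\cO_E}$, the sheaves $(\mR^i\pi_!E_{0,\lambda})^\chi$ vanish for $i\neq4$, and $\cH_\lambda$ is lisse of rank $5$. It is absolutely irreducible on both geometric fibers. Its local monodromy at $0$ is one unipotent Jordan block. At $\infty$ it has Jordan blocks of sizes $1,1,1,2$.
\item Let $L$ be a finite extension of $E$ or of $K_0$, and let $s\in L$ be an $m$-th power with $|s|>1$. Then inertia acts on $\cH_{\lambda,s}$ unipotently and nontrivially.
\item If moreover $L$ has finite residue field $\bF_q$, then a geometric Frobenius element has eigenvalues $\alpha_1,\alpha_2,\alpha_3,\alpha_4,q\alpha_4$ on $\cH_{\lambda,s}$, where
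\[
 \alpha_j=-\prod_{k=1}^5J(\chi_j^{-1},\chi_k)\in E_0.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) Compactify the family of tori $\{u_1\cdots u_5=s\}$ by a smooth projective toric variety on which every $u_k$ is a morphism to $\mathbb P^1$. Any four of the $u_k$ form a basis of the character lattice, and for $s\neq1$ they cannot all five equal $1$. So over $\bG_m\setminus\{1\}$, the divisors $\{u_k=1\}$ and the toric boundary form a relative normal crossings divisor. Our Kummer sheaf is tame along it, and hence its higher direct images with compact support are lisse. By Abhyankar's lemma they are tame along $0,1,\infty$, and they have the same monodromy on the two geometric fibers.

On the special fiber, $(\mR\pi_!E_{0,\lambda})^\chi$ is the multiplicative convolution of the five sheaves $\cL_{\chi_k}(1-u)$. Geometrically, and up to shift, this is Katz's hypergeometric complex with characters $(1,1,1,1,1)$ at $0$ and $(\chi_1,\dots,\chi_5)$ at $\infty$. These two lists are disjoint. By \cite[Theorem 8.4.2]{Katz}, the complex is a single irreducible middle extension sheaf on $\bG_m$, of rank $5$ and placed in degree $4$. At each of $0$ and $\infty$ it has one Jordan block for each distinct character, of size equal to the multiplicity of that character.

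(2) Pull $\cH_\lambda$ back to $\Spec\cO_L[\![\tau]\!][\frac1\tau]$ along $s=\tau^{-m}$. By Abhyankar's lemma, the fundamental group of this scheme is an extension of the Galois group of the residue field by $\prod_{\ell\neq p}\bZ_\ell(1)$. By (1), the latter group acts unipotently and nontrivially. Specializing $\tau$ to a nonzero element of the maximal ideal of $\cO_L$ maps the inertia group of $L$ onto an open subgroup of $\prod_{\ell\neq p}\bZ_\ell(1)$.

(3) By the proof of (2), we may compute the eigenvalues over $\bF_q(\!(\tau)\!)$. The sheaves $\cL_{\chi_j}(\tau^{-m})$ are trivial. So the inertia invariants are the direct sum of the four lines $(\cH_\lambda\otimes\cL_{\chi_j^{-1}})^{I_\infty}$ with $1\leq j\leq4$. The sheaf $\cH_\lambda\otimes\cL_{\chi_j^{-1}}$ has no global sections on $\bG_{m,\overline{\bF}_p}$. Hence the $j$-th line injects into
\[
 \mH^1_c(\bG_{m,\overline{\bF}_p},\cH_\lambda\otimes\cL_{\chi_j^{-1}})=\bigotimes_{k=1}^5\mH^1_c\big(\bG_{m,\overline{\bF}_p},\cL_{\chi_j^{-1}}(u)\otimes\cL_{\chi_k}(1-u)\big).
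\]
The $k$-th factor is a line on which Frobenius acts by $-J(\chi_j^{-1},\chi_k)$. This gives $\alpha_1,\dots,\alpha_4$. The remaining eigenvalue belongs to the top of the block of size two, so it is $q\alpha_4$.
\end{proof}

\begin{lem}\label{lem: Stickelberger}
Let $v$ be the valuation of $E$ with $v(q)=1$. Then $v(\alpha_1)=v(\alpha_2)=v(\alpha_3)=1$ and $v(\alpha_4)=3$.
\end{lem}

\begin{proof}
For $r\in\bZ/6$, let $x_k$ be the fractional part $\{p^ra_k/m\}$. If $\chi_k\neq\chi_j$, Stickelberger's theorem says that $v(J(\chi_j^{-1},\chi_k))$ is the average over $r$ of
\[
 x_j+(1-x_k)-\{x_j-x_k\}.
\]
This number is $1$ if $x_k<x_j$, and $0$ otherwise. If $\chi_k=\chi_j$, the Jacobi sum is $\pm1$. So $v(\alpha_j)$ is the average of $\#\{k:x_k<x_j\}$.

As $r$ runs over the even classes, $m(x_1,x_2,x_3)$ runs over the cyclic permutations of $(1,p^2,p^4)$. As $r$ runs over the odd classes, it runs over those of $(p,p^3,p^5)$. In all cases $x_4=x_5=x_1+x_2+x_3$. The lemma follows.
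\end{proof}

\subsection{Hodge numbers and monodromy}

Let $\bM=(\mR^4\pi_!E_0)^\chi$, a local system of $E_0$-vector spaces on $S(\bC)$.

\begin{lem}\label{lem: Hodge}
The map $\bM\to\mR^4f_*E_0$ is injective. For every embedding $\sigma\colon E_0\to\bC$, the Hodge filtration of $\bM\otimes_\sigma\bC$ has jumps $0,1,2,3,4$, and its algebraic monodromy group has Lie algebra $\ksl_5$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem: l-adic}(1), $\bM$ is irreducible. So it lies in a single graded piece of the weight filtration of $\mR^4\pi_!E_0$, of some weight $w\leq4$. This piece is a polarizable variation whose Hodge filtration has jumps in $[0,w]$. The logarithm $N$ of the unipotent part of the monodromy at $0$ commutes with $A$, and has type $(-1,-1)$ for the limit mixed Hodge structure \cite[Theorem 6.16]{Schmid}. Since $N^4\neq0$ on $\bM\otimes_\sigma\bC$, the Hodge filtration of this eigenspace has five consecutive jumps. Thus $w=4$ and the jumps are $0,\dots,4$. The kernel of $\mR^4\pi_!E_0\to\mR^4f_*E_0$ has weights $\leq3$, which gives the injectivity.

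The monodromy Lie algebra is semisimple. It contains a regular nilpotent element, so it acts irreducibly. It also contains a nilpotent element of rank one, coming from $\infty$. The irreducible semisimple subalgebras of $\ksl_5(\bC)$ are $\ksl_2$, $\mathfrak{so}_5$ and $\ksl_5$. The first two preserve a nondegenerate quadratic form, and therefore contain no element of rank one.
\end{proof}

\subsection{The crystalline subrepresentation}

For $s\in S(\barK)$, put $M_s=\bM_s\otimes_{E_0}E$. This is a Galois representation of dimension $5$ over $E$. Since $a_1=1$, the map $\chi\colon\Qp[A]\to E$ is surjective. So the trace $E\to\Qp$ identifies $M_s$ with an $A$-isotypic summand of the image of $\mH^4_c(\cU_s,\Qp)$ in $\mH^4_p(X_s)$. That image is the kernel of restriction to the normalization of the boundary divisor \cite[III, 8.2.7]{Deligne}, so it is respected by the comparison isomorphisms. Consequently
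\[
 D_C(M_s)=\bigoplus_{\sigma\colon E\to C}D_\sigma,\qquad D_\sigma=\bM_s\otimes_{E_0,\sigma}\bC,
\]
where $\sigma$ runs over the six $\Qp$-embeddings. Moreover, the spaces $D_C(M_s)$ are the fibers of a horizontal subbundle of $\cH^4_{\dR}(X/S)$.

\begin{lem}\label{lem: slopes}
If $|s|>1$, the isocrystal $D_{\pst}(M_s)$ has slopes $1,3,4$ with multiplicities $18,6,6$.
\end{lem}

\begin{proof}
By Theorem~\ref{thm: Shimizu} and the preceding paragraph, the slopes are locally constant in $s$. So we may assume that $s$ is an $m$-th power in a finite extension $L/E$, with residue field $\bF_q$, over which $M_s$ is semistable.

We use Ochiai's theorem \cite[Theorem D]{Ochiai}: for a smooth proper variety over a finite extension of $\Qp$, a geometric Frobenius element has the same alternating trace on $\ell$-adic cohomology as on the Weil--Deligne representations attached to $p$-adic cohomology, and this trace is an integer. By additivity and resolution of singularities, the same holds for the cohomology with compact support of any variety.

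For $a\in A$ and $r\geq1$, apply this over the unramified extension of $L$ of degree $r$, to the unramified twist of $\cU_s$ defined by $a$. We find that $a\Phi^r$ has the same alternating trace in both theories, where $\Phi$ is a geometric Frobenius element of $L$. Now average against $\chi^{-1}$. The $\chi$-part of the cohomology lives in degree $4$. So the linearized Frobenius has eigenvalues $\alpha_1,\alpha_2,\alpha_3,\alpha_4,q\alpha_4\in E$ on the $\chi$-eigenspace of $D_{\mathrm{st}}(M_s)$. The other five eigenspaces are the translates of this one under $\varphi$. We conclude by Lemma~\ref{lem: Stickelberger}.
\end{proof}

\begin{prop}\label{prop: V}
Let $s\in S(K_0)$ with $|s|>1$.
\begin{enumerate}
\item The slope one part of $D_{\pst}(M_s)$ corresponds to an $E$-linear subrepresentation $V_s\subset M_s$ of dimension $3$. It is potentially crystalline, with Hodge--Tate weights $0,1,2$ at every embedding $\sigma$.
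\item For very general $s$, it is irreducible over $E$ on every open subgroup of $\Gal_{K_0}$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The slope one part is stable under $\varphi$, under $E$, and under the Galois action. It is killed by the monodromy operator, since $0$ is not a slope. It has $t_N=18$. It meets each $D_\sigma$ in a subspace of dimension $3$, so Lemma~\ref{lem: Hodge} gives $t_H\geq6(0+1+2)=18$. Weak admissibility of $D_{\pst}(M_s)$ forces equality. Hence the weights are $0,1,2$ at each $\sigma$, and the slope one part is weakly admissible. By \cite{CF} it comes from a subrepresentation.

(2) Let $s$ be as in Proposition~\ref{prop: spreading}. Suppose that $V'\subset V_s$ is stable under $E$ and an open subgroup, and has dimension $r\in\{1,2\}$ over $E$. Write $D_C(V')=\bigoplus D'_\sigma$. We have $t_H(V')=t_N(V')=6r>6\binom r2$, so $D'_\sigma\cap F^r\neq0$ for some $\sigma$. This is a closed condition on the filtration, defined over $\Qpbar$. By Proposition~\ref{prop: spreading}, with $Y$ a point, it holds on the formal neighborhood of $s$.

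By analytic continuation over $\bC$, the condition holds for all monodromy translates of the Hodge filtration. By Lemma~\ref{lem: Hodge}, $D'_\sigma$ then meets every $\mathrm{SL}(D_\sigma)$-translate of $F^rD_\sigma$ nontrivially. This is absurd, since these subspaces have dimensions $r$ and $5-r$.
\end{proof}

\section{Proofs of the applications}\label{sec: proofs}

\subsection{Proofs of Theorems~\ref{thm: main} and \ref{thm: Torelli}}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Let $f\colon X\to S$ be as in Construction~\ref{constr: family}. Choose $s\in S(K_0)$ with $|s|>1$ for which both Proposition~\ref{prop: V}(2) and Theorem~\ref{thm: rigidity}, with $n=4$, hold. Choose $K$ such that $V_s$ is crystalline over $K$ and $s$ is an $m$-th power in $K$. Let $V\subset V_s$ be an irreducible $\Qp$-linear subrepresentation of $\Gal_K$. The subspaces $eV$ with $e\in E$ span $V_s$, so $V_s\cong V^{\oplus r}$ for some $r$.

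Suppose that $V$ occurs in $\mH^i_p(Y)$. After replacing $Y$ by $r$ disjoint copies of itself, we may assume that $V_s$ does. Let $\kg_s=\ka\oplus\kb$ be the decomposition given by Theorem~\ref{thm: rigidity}. By Lemma~\ref{lem: Hodge}, $\kg_s\otimes E_0$ surjects onto the simple Lie algebra $\ksl(\bM_s)$. So one of $\ka\otimes E_0$ and $\kb\otimes E_0$ does.

Assume that it is $\kb\otimes E_0$. Then $\kb\otimes E\to\ksl_E(M_s)$ is surjective. Applying $D_C$, we get for each $\sigma$ a surjection
\[
 D_C(\kb\otimes\Qp)\to\ksl(D_\sigma).
\]
It respects the gradings by slopes, so it is surjective on the parts of slope zero. Elements of slope zero preserve $D_C(V_s)$, and the slope zero part of $\ksl(D_\sigma)$ surjects onto $\End(D_C(V_s)_\sigma)$. Therefore $D_C(\kb_{V_s})$ surjects onto $\End(D_C(V_s)_\sigma)$. Since $D_C(V_s)_\sigma$ has weights $0,1,2$, some element of $D_C(\kb_{V_s})$ does not map $F^2$ into $F^1$. This contradicts Theorem~\ref{thm: rigidity}(2).

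Hence $\ka\otimes E_0$ surjects onto $\ksl(\bM_s)$. Let $\lambda\mid\ell$ with $\ell\neq p$. By Theorem~\ref{thm: rigidity}(1), $\ksl(\cH_{\lambda,s})$ is a subquotient of $\End\mH^i_\ell(Y)\otimes E_{0,\lambda}$ on an open subgroup of $\Gal_K$. By Lemma~\ref{lem: l-adic}(2), every open subgroup has infinite image on $\ksl(\cH_{\lambda,s})$. So it has infinite image on $\mH^i_\ell(Y)$. If $Y$ had good reduction over a finite extension $L/K$, then $\Gal_L$ would act trivially on $\mH^i_\ell(Y)$ by smooth and proper base change.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: Torelli}]
Apply Theorem~\ref{thm: rigidity} to the universal smooth hypersurface. Let $P\subset\mH^n_B(X_{\barK})$ be the primitive part and let $r=\dim P$. Our hypotheses give $r\geq52$ and $h^{n,0}\geq2$. By \cite{Beauville}, $\kg_s$ is $\mathfrak{sp}(P)$ or $\mathfrak{so}(P)$. It is therefore absolutely simple, and $-n\leq-2$ is one of its Hodge--Tate weights. Taking $V=\mH^n_p(X_{\barK})$ in part (2), we get $\kb=0$.

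By part (1), $\kg_s$ acts faithfully on $\mH^n_B(Y)$, compatibly with Hodge structures. This space has dimension $r$ or $r+1$. The only nontrivial irreducible representation of $\kg_s\otimes\bC$ of dimension at most $r+1$ is the standard one. So $\Hom_{\kg_s}(P,\mH^n_B(Y))$ is a rational Hodge structure of weight $0$ and dimension $1$, and thus has type $(0,0)$. A generator embeds $P$ as a Hodge substructure of $\mH^n_B(Y)$. Its complement is zero for odd $n$, and is $\bQ(-n/2)$ for even $n$. This proves the first assertion.

If $Y$ is a hypersurface of degree $d$, it follows that $X_\bC$ and $Y_\bC$ have isomorphic primitive rational Hodge structures. Donagi's theorem \cite{Donagi}, in the form given in \cite[Introduction]{Voisin}, then gives $X_\bC\cong Y_\bC$, provided that $X_\bC$ avoids countably many proper subvarieties of the parameter space. (None of the exceptions to that theorem has $d\geq n+3$.) Each of these subvarieties meets the $K$-points in a nowhere dense set. Finally, $\barK$-varieties that become isomorphic over $C$ are isomorphic over $\barK$.
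\end{proof}

\subsection{Weights in $\{0,1\}$}

The next statement is a standard consequence of Serre--Tate theory; see \cite{Volkov} for the finer question over $\Qp$. It shows that the weights in Theorem~\ref{thm: main} cannot be confined to a shorter interval.

\begin{prop}\label{prop: weights 0 1}
Every crystalline representation $V$ of $\Gal_K$ with Hodge--Tate weights in $\{0,1\}$ is a direct summand of $\mH^1_p(B_{\barK})$ for an abelian scheme $B$ over $\cO_K$.
\end{prop}

\begin{proof}
By \cite[Corollary 2.2.6]{Kisin}, $V^\vee$ is the rational Tate module of a $p$-divisible group $\mathcal G$ over $\cO_K$. Give $\mathcal G'=\mathcal G\times\mathcal G^\vee$ its standard principal quasi-polarization. Its Newton polygon is symmetric, so it is that of a polarized abelian variety $B_0$ over $\overline{\bF}_p$ \cite{Tate}. Polarized isocrystals over $\overline{\bF}_p$ are classified by their Newton polygons \cite{RR}. After changing $B_0$ by an isogeny, we may therefore identify $B_0[p^\infty]$ with the special fiber of $\mathcal G'$, in such a way that a polarization of $B_0$ corresponds to a $\bZ_p$-multiple of the quasi-polarization. The Serre--Tate theorem gives a polarized formal lift of $B_0$ with $p$-divisible group $\mathcal G'$. It is algebraic by Grothendieck's existence theorem.
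\end{proof}

\subsection{Failure over a finite residue field}

\begin{example}\label{example: finite}
Let $p\geq5$ and let $L$ be the unramified quadratic extension of $\Qp$. Let $X\subset\mathbb P^3_L$ be any surface of degree $p+1$ that reduces to the Fermat surface. The second cohomology of that surface is spanned by the classes of its lines, which are defined over $\bF_{p^2}$. So $\varphi^2=1$ on $D=D_{\mathrm{cris}}(\mH^2_p(X_{\overline L})(1))$, whose weights are $-1,0,1$.

If $v$ were a nonzero vector in $F^1\cap\varphi F^0$, the span of $v$ and $\varphi v$ would be a sub-isocrystal with $t_H>t_N=0$. Hence $F^1\cap\varphi F^0=0$, and counting dimensions gives
\[
 D=F^1\oplus(F^0\cap\varphi F^0)\oplus\varphi F^1.
\]
So the filtered $\varphi$-module $D$ depends only on the Hodge numbers. All the surfaces $X$, which fill an open subset of the $L$-points of the parameter space, therefore have isomorphic Galois representations. Thus Theorem~\ref{thm: Torelli} does not hold with $L$ in place of $K$.
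\end{example}

\end{document}
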